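# A Parallel Repetition Theorem for Entangled Games without Abelian Embeddings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that parallel repetition reduces the entangled value of a $k$-player game exponentially fast, for every $k$ and every winning predicate, provided that the questions satisfy no nontrivial linear equation over an Abelian group. More strongly, if such a game has entangled value $\omega$, the probability of winning at least $(\omega+\delta)n$ of $n$ copies is $\exp(-\Omega(n))$. For three or more entangled players and general predicates, such decay was previously known for independent questions [CWY15].

The GHZ distribution, defined by $x_1+x_2+x_3=0$, was proposed as the hardest case of classical multi-player parallel repetition [DHVY17, HR20]. The classical problem has since been solved [Gem26]. Our theorem shows that, for entangled players, linear equations of this kind are the only possible obstacle. The proof combines a dimension-free inverse theorem for matrix-valued functions with an extrapolation from noisy questions to noiseless ones.

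The GHZ distribution itself is outside the scope of the theorem. For arbitrary distributions we prove only that repetition strictly decreases the entangled value.

## 1 Introduction

A $k$-player game is played between a referee and $k$ players who cannot communicate. The referee draws questions $(x_1,\dots,x_k)$ from a distribution $\mu$, sends $x_j$ to player $j$, and applies a predicate to the questions and the answers. The *entangled value* $\omega^*(\mathcal G)$ is the supremum of the winning probability when the players may share a quantum state. In the repeated game $\mathcal G^n$, they receive $n$ independent question tuples at once and must win all $n$ copies. The basic problem is whether $\omega^*(\mathcal G)<1$ forces $\omega^*(\mathcal G^n)$ to decay, and how fast.

For classical players the answer is now known. Raz [Raz98] proved exponential decay for two players. For more players, the only general bound was for a long time the very slow one of Verbitsky [Ver96]. Holmgren and Raz [HR20] proved polynomial decay for the GHZ game. A line of subsequent work, including [BBK+26, BM26], led to exponential decay for all classical games [Gem26] (see [Mit26]).

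For two entangled players, polynomial decay is due to Yuen [Yue16] and exponential decay to OpenAI [OAI26] (see also [Jai26]). For three or more entangled players, the results we know of are much more restricted. They cover independent questions [CWY15], games that remain hard for suitable non-signaling players [LW16], and the bias of XOR games under XOR repetition [ZWH26]. Table 1 summarizes the situation for general predicates.

| Players | Questions | Previous bound | This paper |
|---|---|---|---|
| $2$ | arbitrary | $\exp(-\Omega(n))$ [OAI26] | $\exp(-\Omega(n))$ |
| $\ge 3$ | independent | $\exp(-\Omega(n))$ [CWY15] | $\exp(-\Omega(n))$ |
| $\ge 3$ | no Abelian embedding | $\le\omega^*(\mathcal G)$ (trivial) | $\exp(-\Omega(n))$ |
| $\ge 3$ | arbitrary | $\le\omega^*(\mathcal G)$ (trivial) | $<\omega^*(\mathcal G)$ |

*Table 1: Bounds on $\omega^*(\mathcal G^n)$ for large $n$, when $0<\omega^*(\mathcal G)<1$.*

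### 1.1 Abelian Embeddings

Following Bhangale, Khot and Minzer [BKM22], an *Abelian embedding* of $\mu$ is a tuple of maps $\sigma_j$ from the question alphabets to an Abelian group, not all constant, such that
$$\sigma_1(x_1)+\dots+\sigma_k(x_k)=0\qquad\text{for all }x\in\operatorname{Supp}(\mu).$$

Our main result, Theorem 8.1, gives exponential decay and concentration for every entangled game whose question distribution has no Abelian embedding. There is no restriction on the predicate, the number of players or the dimension of the shared state. The rate depends on the game, and we do not optimize it.

The hypothesis holds for distributions with full support and for the connected distributions of [DHVY17]. It also holds for distributions that are as strongly correlated as GHZ. An example is the uniform distribution on solutions of $x_1x_2x_3=1$ in a finite non-Abelian simple group, where any two questions determine the third. (An embedding would give a nontrivial homomorphism to an Abelian group.) Moreover, the hypothesis is typical even for sparse supports: $O_k(N^2)$ random tuples out of $[N]^k$ suffice (Fact 3.3).

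We do not settle decay for distributions that have an Abelian embedding, such as the GHZ distribution. What we can show for every game with $0<\omega^*(\mathcal G)<1$ is that $\omega^*(\mathcal G^n)<\omega^*(\mathcal G)$ once $n>|\operatorname{Supp}(\mu)|$ (Theorem A.1). The corresponding statement for non-signaling players is false [HY19].

## 2 Technical Overview

We bound the probability of winning a random set $S$ of $s=\alpha n$ coordinates, for a small constant $\alpha$. Once the questions and answers in $S$ are fixed, each player's measurement operator is a matrix-valued function $F_j$ of that player's remaining questions. We therefore study operators of the form
$$\mathbb E_{\mathbf x\sim\mu^{n-s}}\big[F_1(\mathbf x_1)\otimes\dots\otimes F_k(\mathbf x_k)\big].\tag{1}$$
The proof has three steps.

1. We show that (1) is small whenever some $F_j$ is sensitive to noise, with a bound that is polynomial and independent of the dimension.
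2. We deduce that (1) is exponentially close to a signed combination of its noisy versions, with coefficients of modest size.
3. We show that if the questions outside $S$ are noisy, then the probability of winning $S$ is not much more than $\omega^*(\mathcal G)^s$.

**Eliminating Players.** The Cauchy–Schwarz inequality removes one player from (1) at the price of doubling the others. We use it to remove everything except copies of $F_1$. By induction on $k$, we first enlarge the support so that, for any one player, the others can receive arbitrary prescribed questions. In the enlarged support, the copies of $F_1$ can exchange their questions. The absence of embeddings then lets us change the question of a single copy while fixing all the others, which means that $F_1$ is stable under noise.

The scalar form of this inverse statement was conjectured in [BKM22] and proved for $k=3$ in [BKM22, BKM23]. We use the path trick from that line of work, and our exchange argument is inspired by the swap norm of [BKLM24]. The operator Cauchy–Schwarz inequality is due to Haagerup [Haa85]. It was applied to entangled games in [DSV15], and was combined with the gluing method of [BM26] in [ZWH26].

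**Extrapolation from Noisy Questions.** Adding noise at a constant rate may change (1) far too much, since the probabilities of interest are exponentially small. We instead use $r$ different noise rates, with coefficients that cancel the effect of the noise to order $r$. This is Richardson extrapolation, familiar from quantum error mitigation [TBG17]. The inverse theorem makes the error at most $\eta^r$, for any constant $\eta>0$ that we choose, while the coefficients have total size at most $9^{kr}$ whatever $\eta$ is. We can thus take $r$ to be a small fraction of $s$.

**Hardness with Noisy Questions.** Under noise, a constant fraction of the coordinates have independent questions. These play the role of the "confuse" coordinates of [FK00] or the anchors of [BVY17]. Conditioning on all other coordinates reduces the analysis to the known argument for independent questions [CS14, JPY14, CWY15].

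## 3 Preliminaries

All alphabets are finite. For a distribution $\mu$ on $\prod_{j\in J}X_j$, we write $\mu_j$ and $\mu_K$ for its marginals, and we always delete letters of probability zero from the alphabets. Boldface denotes $n$-tuples, so $\mathbf x\sim\mu^n$ gives player $j$ the string $\mathbf x_j\in X_j^n$. Standard facts about quantum entropy are collected in Appendix B.

### 3.1 Entangled Games

**Definition 3.1.** A *$k$-player game* is a tuple $\mathcal G=(X,A,\mu,V)$, where $X=\prod_jX_j$, $A=\prod_jA_j$, $\mu$ is a distribution on $X$, and $V:X\times A\to\{0,1\}$. A *strategy* consists of a unit vector $\psi$ in a finite-dimensional space $\bigotimes_jH_j$ and, for each $j$ and $x\in X_j$, a projective measurement on $H_j$ with outcomes in $A_j$. The supremum of the winning probability is $\omega^*(\mathcal G)$.

By Naimark dilation, general measurements give the same value.

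### 3.2 Abelian Embeddings

The *$(i,j)$-graph* of $\mu$ is the bipartite graph on $X_i\sqcup X_j$ whose edge set is $\operatorname{Supp}(\mu_{\{i,j\}})$.

**Fact 3.2.** *If $\mu$ has no Abelian embedding, then neither does any marginal $\mu_K$, and every $(i,j)$-graph is connected.*

*Proof.* An embedding of $\mu_K$ extends by zero maps. If the $(i,j)$-graph is disconnected and $C$ is a component, take $\sigma_i=1_C$ and $\sigma_j=-1_C$. ∎

The next fact only illustrates the hypothesis and is not used later.

**Fact 3.3.** *Draw independent uniform tuples from $[N]^k$ until every letter has appeared and there is no Abelian embedding. The expected number of draws is $O(N^2k\log k)$.*

*Proof.* View tuples as indicator vectors in $\mathbb Z^{kN}$, and let $\Lambda$ be the lattice generated by those drawn so far. We are done when $\Lambda$ contains all tuples. Until then, the next tuple lies outside $\Lambda$ with probability at least $1/N$. Indeed, either two letters of some player differ modulo $\Lambda$, or all tuples have the same nonzero class.

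The rank increases at most $kN$ times, and each increase multiplies the covolume by at most $\sqrt k$. Every other enlargement at least halves the covolume, which is always at least $1$. So there are $O(kN\log k)$ enlargements. ∎

### 3.3 Matrix-Valued Functions

We write $\|\cdot\|$ for the operator norm and $\overline F$ for the entrywise complex conjugate. The symbol $F^\pm$ stands for one of $F,\overline F$ when it does not matter which. A function with values in square matrices of any size is *bounded* if $\|F\|\le1$ everywhere. Tensor products, conjugates and conditional expectations of bounded functions are bounded. We reorder tensor factors freely inside norms.

For a matrix-valued function on a finite probability space, put
$$\|F\|_{\mathrm{OH}}=\big\|\mathbb E[F\otimes\overline F]\big\|^{1/2}.$$
This is the norm of Pisier's operator Hilbert space [Pis96].

The noise operator $T_\theta$ on functions on $X_j^n$ keeps each coordinate with probability $\theta$ and otherwise resamples it from $\mu_j$. The space $L^2(\mu_j^n)$ is an orthogonal sum of levels $d=0,\dots,n$, and $T_\theta$ acts on level $d$ as multiplication by $\theta^d$. Linear operators act on matrix-valued functions entrywise.

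## 4 Key Lemmas

The first lemma is known [Haa85, Pis96]. We include its short proof.

**Lemma 4.1.** *Let $F,G$ be matrix-valued functions on a finite probability space.*

1. *$\|\mathbb E[F\otimes G]\|\le\|F\|_{\mathrm{OH}}\|G\|_{\mathrm{OH}}$. If $G$ is bounded then $\|G\|_{\mathrm{OH}}\le1$.*
2. *If $L,L'$ are linear maps between $L^2$ spaces with $\|Lf\|_2\le\|L'f\|_2$ for every scalar function $f$, then $\|LF\|_{\mathrm{OH}}\le\|L'F\|_{\mathrm{OH}}$.*

*Proof.* Let $N(F)^2=\max_{a,b}\mathbb E\|a^{1/2}Fb^{1/2}\|_{\mathrm{HS}}^2$, over positive semidefinite $a,b$ of Hilbert–Schmidt norm $1$. Identify vectors with matrices, so that $F\otimes\overline G$ maps $\xi$ to $F\xi G^*$. By the singular value decomposition, unit vectors can be written as $\xi=b^{1/2}u\,b'^{1/2}$ and $\zeta=a^{1/2}v\,a'^{1/2}$, with $a,a',b,b'$ as above and $u,v$ partial isometries. Then
$$\operatorname{tr}(\zeta^*F\xi G^*)=\operatorname{tr}\big(v^*(a^{1/2}Fb^{1/2})\,u\,(a'^{1/2}Gb'^{1/2})^*\big).$$
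Cauchy–Schwarz gives $\|\mathbb E[F\otimes\overline G]\|\le N(F)N(G)$. Taking $G=F$, $\xi=b$ and $\zeta=a$ shows that $N(F)=\|F\|_{\mathrm{OH}}$. Since $N(\overline G)=N(G)$, the first item follows. For the second, apply the hypothesis to each entry of $a^{1/2}Fb^{1/2}$. ∎

**Lemma 4.2 (Doubling).** *Let $\nu$ be a distribution on $\Omega$ and let $u:\Omega\to U$. Let $\nu'$ be the law of two samples from $\nu$ that have the same value of $u$ and are conditionally independent given it. For every matrix-valued $\Psi$ on $\Omega^n$ and bounded $G$ on $U^n$,*
$$\big\|\mathbb E_{\nu^n}[\Psi(\mathbf z)\otimes G(u(\mathbf z))]\big\|^2\le\big\|\mathbb E_{\nu'^n}[\Psi(\mathbf z)\otimes\overline\Psi(\mathbf z')]\big\|.$$
*The support of $\nu'$ consists of all pairs $z,z'\in\operatorname{Supp}(\nu)$ with $u(z)=u(z')$.*

*Proof.* Apply Lemma 4.1 to $G$ and $\mathbb E[\Psi\mid u(\mathbf z)]$. ∎

We call this operation *doubling over $u$*. Given two players $i\ne j$, a *walk* is a sequence $q^1,\dots,q^m\in\operatorname{Supp}(\mu)$ with $q^t_j=q^{t+1}_j$ for odd $t$ and $q^t_i=q^{t+1}_i$ for even $t$.

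**Lemma 4.3 (Walks).** *Let $m\ge2$ be a power of two. There is a distribution $\nu$ whose support is the set of all walks of length $m$, with $q^1\sim\mu$, such that for all $n$ and all bounded functions $F_l$,*
$$\Big\|\mathbb E_{\mu^n}\bigotimes_lF_l\Big\|^m\le\Big\|\mathbb E_{\nu^n}\Big[F_i(\mathbf q_i^1)\otimes\overline{F_i}(\mathbf q_i^m)\otimes\bigotimes_{t=1}^m\bigotimes_{l\ne i,j}F_l^\pm(\mathbf q_l^t)\Big]\Big\|.$$

*Proof.* For $m=2$, double over $q_j$, removing $F_j$. To pass from $m$ to $2m$, double over $q_i^m$, removing $\overline{F_i}(\mathbf q_i^m)$, and list the second walk backwards. ∎

## 5 Eliminating Players

In this section we prove the following inverse theorem.

**Theorem 5.1.** *Let $k\ge2$, and let $\mu$ be a distribution on $X_1\times\dots\times X_k$ with no Abelian embedding. There are $C\ge1$ and $\rho\in(0,1)$ such that for all $n$, all bounded $F_1,\dots,F_k$ of any dimensions, and every $i$,*
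$$\Big\|\mathbb E_{\mathbf x\sim\mu^n}\bigotimes_jF_j(\mathbf x_j)\Big\|^C\le\|T_\rho F_i\|_{\mathrm{OH}}.$$

The induction needs a stronger statement, in which some additional players are carried along without being eliminated. For a distribution $\mu$ on $\prod_{j\in J}X_j$ and a bounded $F$ on $X_i^n$, define
$$\operatorname{cor}_{\mu,i}(F)=\sup\Big\|\mathbb E_{\mu^n}\Big[F(\mathbf x_i)\otimes\bigotimes_{j\ne i}F_j(\mathbf x_j)\Big]\Big\|,$$
where the supremum is over bounded $F_j$ of all dimensions.

**Definition 5.2.** Let $i\in K\subseteq J$ and $L=J\setminus K$. A *link* for $(\mu,K,i)$ is a distribution $\gamma$ on $X_i\times X_i\times\prod_{l\in L}P_l$, for some finite sets $P_l$, together with maps $\kappa_l:X_l\to P_l$ and a constant $C\ge1$, such that:

- **(L1)** The first marginal of $\gamma$ is $\mu_i$.
- **(L2)** The marginal of $\gamma$ on $X_i\times X_i$ has full support.
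- **(L3)** For every $q\in\operatorname{Supp}(\mu)$, the tuple $\big(q_i,q_i,(\kappa_l(q_l))_{l\in L}\big)$ is in $\operatorname{Supp}(\gamma)$.
- **(L4)** $\operatorname{cor}_{\mu,i}(F)^C\le\operatorname{cor}_{\gamma,1}(F)$ for all $n$ and all bounded $F$.

**Proposition 5.3.** *If $|K|\ge2$ and $\mu_K$ has no Abelian embedding, then $(\mu,K,i)$ has a link for every $i\in K$.*

*Proof of Theorem 5.1, assuming Proposition 5.3.* Take $K=J=[k]$. The link is a distribution of pairs $(x,x')$ with full support. Hence $f\mapsto\mathbb E[f(x)\mid x']$ preserves constants and means, and has norm at most some $\rho\in(0,1)$ on functions of mean zero. Taking tensor powers gives $\|\mathbb E[f(\mathbf x)\mid\mathbf x']\|_2\le\|T_\rho f\|_2$ for scalar $f$ on $X_i^n$. By Lemma 4.1,
$$\operatorname{cor}_{\gamma,1}(F_i)\le\big\|\mathbb E[F_i(\mathbf x)\mid\mathbf x']\big\|_{\mathrm{OH}}\le\|T_\rho F_i\|_{\mathrm{OH}}.$$
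Now apply (L4), and take the largest $C$ and $\rho$ over all $i$. ∎

We prove Proposition 5.3 by induction on $|K|$, for all $J$ and $\mu$ at once.

### 5.1 Two Players

**Lemma 5.4.** *For any $\mu$ and $K=\{i,j\}$, there is a distribution $\gamma$ satisfying (L1), (L3) and (L4), in which $(x,x')$ has positive probability whenever $x$ and $x'$ are in the same component of the $(i,j)$-graph.*

*Proof.* Sample a walk as in Lemma 4.3 and output $\big(q_i^1,q_i^m,((q_l^t)_{t\le m})_{l\in L}\big)$. Let $\kappa_l(y)=(y,\dots,y)$. Lemma 4.3 gives (L1) and (L4), and constant walks give (L3). Since a walk may backtrack, for large $m$ any two letters of $X_i$ in the same component are joined by a walk of length exactly $m$. ∎

Together with Fact 3.2, this proves the case $|K|=2$. It also gives a convenient criterion.

**Corollary 5.5.** *Suppose that $\xi$ is a distribution on $X_i\times Y\times\prod_{l\in L}P_l$ that satisfies (L1) and (L4), and whose graph between $X_i$ and $Y$ is connected. Suppose also that there are maps $\kappa_l$ such that for each $q\in\operatorname{Supp}(\mu)$, some tuple $\big(q_i,y,(\kappa_l(q_l))_l\big)$ lies in $\operatorname{Supp}(\xi)$. Then $(\mu,K,i)$ has a link.*

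*Proof.* Apply Lemma 5.4 to the first two players of $\xi$. Compose the maps and multiply the exponents. ∎

### 5.2 Enlarging the Support

From now on let $K=[k]$ with $k\ge3$, let $i=1$, and assume Proposition 5.3 for sets of size $k-1$. The next lemma frees the question of player $j$ at the cost of enlarging the alphabet of player $l$.

**Lemma 5.6.** *Suppose $\mu_K$ has no Abelian embedding. Let $l\in K$ and $j\in K\setminus\{1,l\}$. There is a distribution $\mu'$, on alphabets $X_a'\supseteq X_a$ with $X_a'=X_a$ for $a\in K\setminus\{l\}$, such that:*

1. *$\operatorname{Supp}(\mu)\subseteq\operatorname{Supp}(\mu')$.*
2. *For every $q\in\operatorname{Supp}(\mu)$ and $y\in X_j$, some tuple in $\operatorname{Supp}(\mu')$ has $y$ in position $j$ and agrees with $q$ on $K\setminus\{j,l\}$.*
3. *$\mu'_K$ has no Abelian embedding.*
4. *If $(\mu',K,1)$ has a link, then so does $(\mu,K,1)$.*

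*Proof.* By induction and Fact 3.2, there is a link $\gamma$ for $(\mu,K\setminus\{l\},j)$, with constant $C$ and maps $\kappa_a$ for $a\in L\cup\{l\}$. Sample $q\sim\mu$, and then sample $(q_j,y,(p_a)_a)$ from $\gamma$ conditioned on its first entry. Give $y$ to player $j$, give $(q_a,p_a)$ to each $a\in L\cup\{l\}$, and give $q_a$ to every other player. This defines $\mu'$. For $a\in L\cup\{l\}$, identify $x\in X_a$ with $(x,\kappa_a(x))$.

Items 1 and 2 follow from (L3) and (L2). For item 3, suppose that $\sum_{a\in K}\sigma_a=0$ on $\operatorname{Supp}(\mu'_K)$. By item 1, each $\sigma_a$ is constant on $X_a$. For $a\ne l$ this is the whole alphabet, so $\sigma_l$ is constant too.

For item 4, take bounded functions $F_a$ with $F_1=F$, and define
$$D(\mathbf x_j)=\mathbb E\Big[\bigotimes_{a\ne j}F_a(\mathbf x_a)\ \Big|\ \mathbf x_j\Big].$$
By Lemma 4.1,
$$\Big\|\mathbb E\bigotimes_aF_a\Big\|^2\le\|D\|_{\mathrm{OH}}^2=\Big\|\mathbb E_{\mu^n}\Big[D(\mathbf x_j)\otimes\bigotimes_{a\ne j}\overline{F_a}(\mathbf x_a)\Big]\Big\|\le\operatorname{cor}_{\mu,j}(D)\le\operatorname{cor}_{\gamma,1}(D)^{1/C}.$$
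Substituting the definition of $D$ in the last expression turns it into a correlation over $\mu'$. Player $j$ holds a new bounded function, each $a\in L\cup\{l\}$ holds $F_a(\mathbf x_a)\otimes G_a(\mathbf p_a)$ for some bounded $G_a$, and the other players keep their functions.

If $l\ne1$, this says that $\operatorname{cor}_{\mu,1}(F)^{2C}\le\operatorname{cor}_{\mu',1}(F)$. Since $\mu'_1=\mu_1$, a link for $\mu'$ is also a link for $\mu$, with a larger exponent.

If $l=1$, it says that
$$\operatorname{cor}_{\mu,1}(F)^{2C}\le\sup_G\ \operatorname{cor}_{\mu',1}\big(F(\mathbf x)\otimes G(\mathbf p)\big).$$
Take a link for $\mu'$, with first two entries $(x,p)$ and $z\in X_1'$. Regroup these entries as $x$ and $(p,z)$. All hypotheses of Corollary 5.5 are immediate except connectivity.

Suppose that $x,\tilde x\in X_1$ have a common neighbor in the $(1,j)$-graph of $\mu$. By (L3) for $\gamma$, both $(x,\kappa_1(x))$ and $(\tilde x,\kappa_1(x))$ belong to $X_1'$. By (L2) for the link of $\mu'$, both $x$ and $\tilde x$ are adjacent to $(\kappa_1(x),z)$, for any $z$. The $(1,j)$-graph is connected, so the regrouped graph is connected as well. ∎

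Fix $l$ and apply Lemma 5.6 for each $j\in K\setminus\{1,l\}$ in turn. By item 2, the marginal on $K\setminus\{l\}$ then has full support. Call this *stage $l$*. We perform stages $1,2,\dots,k$ in order. By item 4, it suffices to find a link for the resulting distribution, which we again call $\mu$.

Let $Q_1$ be the support of $\mu_K$ after stage 1, with alphabets $X,Y_2,\dots,Y_k$. It has no Abelian embedding, and later stages do not change $X$. Fix a letter $0$ in each $Y_l$. The final support of $\mu_K$ contains $Q_1$, and contains the following tuples.

- **(a)** By stage 1, a tuple $t_0=(e,0,\dots,0)$. Also, for each $l\ge2$ and $y\in Y_l$, a tuple $t_l(y)$ with some letter $h_l(y)$ in position $1$, with $y$ in position $l$, and with $0$ elsewhere.
- **(b)** By stage 2, for each $a\in X$, a tuple $s(a)=(a,z_a,0,\dots,0)$.
- **(c)** By stage $l\ge3$, for all $a,b\in X$, a tuple $s_l(a,b)$ that begins with $(b,z_a)$, has some letter in position $l$, and has $0$ elsewhere.

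### 5.3 Changing a Single Question

We now eliminate players $2,\dots,k$. Apply Lemma 4.3 to players $2$ and $3$, with a large $m$ to be chosen below. Double over the pair $(q_2^1,q_2^m)$, which removes both remaining copies of $F_2$ and closes the walk into a cycle. Then, for $l=4,\dots,k$ in turn, double over the letters of all copies of player $l$, removing all copies of $F_l$.

The resulting copies of $\mu$ are indexed by the vertices of a graph $\Gamma$, the Cartesian product of a $2m$-cycle and a $(k-3)$-dimensional cube. Color the cycle edges alternately $2$ and $3$, and color the cube directions $4,\dots,k$. The graph $\Gamma$ is simple, connected and bipartite, and each color class is a perfect matching. Let $\Gamma_0$ and $\Gamma_1$ be its sides, with the first copy $w_0$ in $\Gamma_0$.

A *labeling* assigns a tuple $q^w\in\operatorname{Supp}(\mu)$ to each vertex $w$, so that $q^w_l=q^{w'}_l$ whenever $ww'$ has color $l$. The doublings produce a distribution $\nu$ whose support is the set of all labelings, with $q^{w_0}\sim\mu$, such that
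$$\Big\|\mathbb E_{\mu^n}\bigotimes_{a\in J}F_a\Big\|^{|\Gamma|}\le\Big\|\mathbb E_{\nu^n}\bigotimes_{w\in\Gamma}\ \bigotimes_{a\in\{1\}\cup L}F_a^\pm(\mathbf q^w_a)\Big\|.\tag{2}$$
The factors at $w_0$ are not conjugated. When describing a labeling, we specify only the positions in $K$ and complete each tuple arbitrarily within $\operatorname{Supp}(\mu)$.

A labeling gives a pair of strings $u=(q_1^w)_{w\in\Gamma_0}$ and $v=(q_1^w)_{w\in\Gamma_1}$. These pairs are the edges of a bipartite graph. Write $u\sim u'$ if $u$ and $u'$ lie in the same component.

Every $u\in X^{\Gamma_0}$ arises from its *standard labeling*, which puts $s(u_w)$ on each $w\in\Gamma_0$ and on its color-$2$ neighbor. The corresponding $v$ is $u$ transported along the edges of color $2$.

**Claim 5.7.** *If $u'$ is a rearrangement of $u$, then $u\sim u'$.*

*Proof.* Consider a path $w_1w_2w_3w_4$ with colors $2,l,2$, where $w_1\in\Gamma_0$ and $l\ge3$. Let $a=u_{w_1}$ and $b=u_{w_3}$. In the standard labeling of $u$, replace the tuples on this path by
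$$s(a),\quad s_l(a,b),\quad s_l(a,b),\quad s(a).$$
This is a labeling. The two edges of color $2$ carry $z_a$, the middle edge joins equal tuples, and all other edges at these vertices carry $0$.

Its first string is still $u$. Its second string is that of the standard labeling of $u$ with the entries at $w_1$ and $w_3$ exchanged. So this transposition preserves the component. Since $\Gamma$ is connected, such transpositions generate all permutations of $\Gamma_0$. ∎

**Claim 5.8.** *Let $q=(x,y_2,\dots,y_k)\in Q_1$. Suppose $u'$ is obtained from $u$ by replacing $k-1$ entries $x,e,\dots,e$ with $h_2(y_2),\dots,h_k(y_k)$. Then $u\sim u'$.*

*Proof.* Fix $w\in\Gamma_0$, and let $w^l$ be its neighbor of color $l$. For $l\ge3$, let $\hat w^l$ be the color-$2$ neighbor of $w^l$. These vertices are all distinct. By Claim 5.7 we may assume that the replaced entries are $u_w=x$ and $u_{\hat w^l}=e$.

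Modify the standard labeling of $u$ by putting $q$ on $w$, putting $t_l(y_l)$ on each $w^l$, and putting $t_0$ on each $\hat w^l$. The edge $ww^l$ carries $y_l$, and all other edges at the modified vertices carry $0$. So this is a labeling. Its first string is $u$, and its second string is that of the standard labeling of a rearrangement of $u'$. ∎

**Claim 5.9.** *If $m$ is large enough, there is $u^\star\in X^{\Gamma_0\setminus\{w_0\}}$ such that $(a,u^\star)\sim(b,u^\star)$ for all $a,b\in X$.*

*Proof.* Write $[x]$ for the basis vectors of $\mathbb Z^X$. Let $\Lambda$ be the lattice generated by
$$g_q=\sum_{l=2}^k[h_l(y_l)]-[x]-(k-2)[e],\qquad q=(x,y_2,\dots,y_k)\in Q_1.$$
The maps $\sigma_1(x)=-[x]-(k-2)[e]$ and $\sigma_l(y)=[h_l(y)]$, with values in $\mathbb Z^X/\Lambda$, sum to zero on $Q_1$. Since $Q_1$ has no Abelian embedding, $\sigma_1$ is constant. Hence every $[b]-[a]$ is a sum of at most $R$ vectors $\pm g_q$, for some $R$ that does not depend on $m$.

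Choose $m$ and $u^\star$ so that $u^\star$ contains every letter at least $kR$ times. By Claim 5.8, we can add $\pm g_q$ to the vector of letter counts without leaving the component, provided that the $k-1$ letters to be replaced are present. Starting from $(a,u^\star)$, this holds for $R$ steps. We reach a rearrangement of $(b,u^\star)$, and Claim 5.7 finishes the proof. ∎

*Proof of Proposition 5.3.* View the right side of (2) as a correlation between a player holding $u$, a player holding $v$, and, for each $l\in L$, a player holding $(q_l^w)_{w\in\Gamma}$. Apply Lemma 5.4 to the first two players. We obtain a distribution of triples $(u,u',(p_l)_l)$ in which every pair $u\sim u'$ occurs.

Regroup $(u,u')$ as the letter $u_{w_0}$ and the remainder $y=\big((u_w)_{w\ne w_0},u'\big)$. We check the hypotheses of Corollary 5.5.

- The letter $u_{w_0}$ has law $\mu_1$, which gives (L1).
- The function of $\mathbf u$ in (2) is $F_1(\mathbf u_{w_0})$ tensored with a bounded function of the other entries, which gives (L4).
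- Constant labelings, together with (L3) in Lemma 5.4, supply the maps $\kappa_l$.
- By Claim 5.9, the letter $y=(u^\star,(e,u^\star))$ is adjacent to every $a\in X$, so the graph is connected.

Thus $(\mu,K,1)$ has a link. ∎

## 6 Extrapolation from Noisy Questions

Let $\pi=\mu_1\times\dots\times\mu_k$. We call a distribution $\nu$ on $X_1\times\dots\times X_k$ *$\lambda$-noisy* if $\nu\ge\lambda\pi$ pointwise.

**Proposition 6.1.** *Suppose $\mu$ has no Abelian embedding. For every $\eta>0$ there is $\lambda\in(0,1)$ with the following property. For every integer $r\ge1$, there are finitely many $\lambda$-noisy distributions $\nu_t$ and reals $c_t$, with $\sum_t|c_t|\le9^{kr}$, such that for all $n$ and all bounded $F_1,\dots,F_k$,*
$$\Big\|\mathbb E_{\mu^n}\bigotimes_jF_j-\sum_tc_t\,\mathbb E_{\nu_t^n}\bigotimes_jF_j\Big\|\le\eta^r.$$

*Proof.* Let $C$ and $\rho=e^{-a}$ be as in Theorem 5.1. Choose $0<\tau\le a/4$ so small that $k\,9^k(4\tau/a)^{1/C}\le\eta$, and put $\lambda=(1-e^{-\tau})^k$. Given $r$, let $\theta=e^{-\tau/r}$ and define
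$$p(y)=\sum_{t=r}^{2r-1}\binom{2r-1}{t}y^t(1-y)^{2r-1-t}=\sum_{t=r}^{2r-1}b_ty^t.$$
The binomial theorem gives
$$\sum_t|b_t|\le3^{2r-1},\qquad 0\le1-p(y)\le4^r(1-y)^r\quad\text{for }y\in[0,1].$$

Let $M=\sum_tb_tT_{\theta^t}$. If $F$ is bounded, then so are $9^{-r}MF$ and $9^{-r}(F-MF)$. On level $d$, the operator $T_\rho(I-M)$ has the nonnegative eigenvalue
$$\rho^d\big(1-p(\theta^d)\big)\le e^{-ad}\Big(\frac{4\tau d}{r}\Big)^r\le\Big(\frac{4\tau}{a}\Big)^r,$$
where we used $(ad/r)^r\le e^{ad}$. By Lemma 4.1, $\|T_\rho(F-MF)\|_{\mathrm{OH}}\le(4\tau/a)^r$.

Replace $F_j$ by $MF_j$ one player at a time. At each step, the error is a correlation in which one function is $F_j-MF_j$. Dividing every function by $9^r$ and applying Theorem 5.1, we obtain
$$\Big\|\mathbb E_{\mu^n}\bigotimes_jF_j-\mathbb E_{\mu^n}\bigotimes_jMF_j\Big\|\le k\,9^{kr}(4\tau/a)^{r/C}\le\eta^r.$$

Finally, expand each $M$. The term indexed by $t=(t_1,\dots,t_k)$ has coefficient $c_t=\prod_jb_{t_j}$. It is a correlation over the distribution $\nu_t$ obtained from $\mu$ by independently resampling each $x_j$ from $\mu_j$ with probability $1-\theta^{t_j}\ge1-e^{-\tau}$. All $k$ letters are resampled with probability at least $\lambda$, so $\nu_t$ is $\lambda$-noisy. ∎

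## 7 Hardness with Noisy Questions

In this section $\mathcal G=(X,A,\mu,V)$ is any game, and $\omega=\omega^*(\mathcal G)$. Define
$$B=\max_x\frac{\mu(x)}{\pi(x)},\qquad g(x,a)=\frac{\mu(x)}{\pi(x)}V(x,a)\in[0,B].$$
When the questions are drawn from $\pi$, every strategy has $\mathbb E[g]\le\omega$. In a repeated game, $g_i$ denotes the value of $g$ in coordinate $i$.

The next lemma is the argument of [CS14, JPY14, CWY15], in the form we need.

**Lemma 7.1.** *Suppose that entangled players receive questions from $\pi^m$, and that each outputs $m$ answers and possibly further data. Let $E=E_1\cap\dots\cap E_k$ have probability $p>0$, where $E_j$ depends only on the output of player $j$. Then*
$$\mathbb E\Big[\sum_{i=1}^mg_i\ \Big|\ E\Big]\le\omega m+Bk\sqrt{m\ln(1/p)}.$$

*Proof.* Give each player $j$ an additional register in the state $\sum_{\mathbf x}\sqrt{\mu_j^m(\mathbf x)}\,|\mathbf x\rangle$, and let $\Psi$ be the resulting joint state. Let $P_j$ be the projector for $E_j$, controlled on this register. Put $\Phi=p^{-1/2}(P_1\otimes\dots\otimes P_k)\Psi$.

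Fix $j$. Measure player $j$'s question register in $\Phi$, obtaining $Z=(Z_1,\dots,Z_m)$. Let $\varrho_{ZR}$ be the joint state of $Z$ and the system $R$ of all the other players. Dropping $P_j$ shows that $\varrho_{ZR}\le p^{-1}\mu_j^m\otimes\sigma_R$, where $\sigma_R$ is the normalized reduced state of $(\bigotimes_{l\ne j}P_l)\Psi$. By Facts B.1 and B.2, the numbers $\epsilon_{j,i}=D(\varrho_{Z_iR}\,\|\,\mu_j\otimes\varrho_R)$ satisfy
$$\sum_i\epsilon_{j,i}\le\ln(1/p).\tag{3}$$

Now fix $i$, and let $\Pi_{j,x}$ project onto the event that player $j$'s $i$th question is $x$. The root fidelity of $\varrho_{Z_iR}$ and $\mu_j\otimes\varrho_R$ is at least $1-\epsilon_{j,i}/2$ (Fact B.3). Applying Uhlmann's theorem separately for each $x$, we find unitaries $U_{j,x}$ on player $j$'s system with
$$\sum_x\big\|\Pi_{j,x}\Phi-\sqrt{\mu_j(x)}\,U_{j,x}\Phi\big\|^2\le\epsilon_{j,i}.$$
So the isometries
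$$W_j=\sum_x|x\rangle\otimes\Pi_{j,x},\qquad W_j'=\sum_x\sqrt{\mu_j(x)}\,|x\rangle\otimes U_{j,x}$$
differ by at most $\sqrt{\epsilon_{j,i}}$ on $\Phi$. Isometries of different players act on different tensor factors. Replacing them one at a time gives
$$\Big\|\Big(\bigotimes_jW_j\Big)\Phi-\Big(\bigotimes_jW_j'\Big)\Phi\Big\|\le\sum_j\sqrt{\epsilon_{j,i}}.$$

In each of these two states, read a question tuple from the new registers. Then perform the players' original measurements, controlled on their question registers, and keep the $i$th answers. The first state gives the law of coordinate $i$ conditioned on $E$. The second gives the outcome of a single-copy strategy on questions from $\pi$, in which the players share $\Phi$ and begin by applying $U_{j,x_j}$. Therefore
$$\mathbb E[g_i\mid E]\le\omega+B\sum_j\sqrt{\epsilon_{j,i}}.$$
Sum over $i$, and apply Cauchy–Schwarz and (3). ∎

Fix a strategy for $\mathcal G^n$. For $S\subseteq[n]$, let $w_\nu(S)$ be the probability of winning all coordinates in $S$ when the coordinates are independent, those in $S$ are drawn from $\mu$, and the others are drawn from $\nu$.

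**Proposition 7.2.** *Let $\lambda\in(0,1)$ and $0<\epsilon<1-\omega$. There is $\alpha>0$, depending only on $\mathcal G,\lambda,\epsilon$, such that for every $\lambda$-noisy $\nu$, every strategy for $\mathcal G^n$, and every $s\le\alpha n$,*
$$\mathbb E_{|S|=s}\,w_\nu(S)\le(1+sB/\lambda)(\omega+\epsilon)^s.$$

*Proof.* Fix $S$ with $|S|<s$. Let $m=n-|S|$ and $p=w_\nu(S)$, and suppose for now that $p>0$. To sample a coordinate outside $S$, put it in a set $I$ with probability $\lambda$ and draw it from $\pi$. Otherwise draw it from $(\nu-\lambda\pi)/(1-\lambda)$. Let $\mathrm{Win}$ be the event of winning $S$. By the definition of $g$, for $i\notin S$,
$$w_\nu(S\cup\{i\})=\lambda^{-1}\,\mathbb E\big[1_{\mathrm{Win}}\,1_{i\in I}\,g_i\big].\tag{4}$$

Let $H$ consist of $I$ and all questions outside $I$, and let $O$ be the answers in $S$. Together they determine whether $\mathrm{Win}$ occurs. Given $H$, the questions in $I$ have law $\pi^I$, and each value of $O$ is a product event. By Lemma 7.1,
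$$\mathbb E\Big[\sum_{i\in I}g_i\ \Big|\ H,O\Big]\le\omega|I|+Bk\sqrt{m\ln\frac1{\Pr[O\mid H]}}.$$

We average this inequality conditioned on $\mathrm{Win}$. Put $\Delta=\ln(|A|^{|S|}/p)$. Since $\mathbb E\big[1/\Pr[O\mid H]\big]\le|A|^{|S|}$, Jensen's inequality bounds the conditional mean of the logarithm by $\Delta$. Likewise, $\mathbb E\,e^{z(|I|-\lambda m)}\le e^{z^2m/8}$ for all $z>0$, so $\mathbb E\big[|I|\ \big|\ \mathrm{Win}\big]\le\lambda m+\sqrt{m\Delta}$. With (4), this gives
$$\mathbb E_{i\notin S}\,w_\nu(S\cup\{i\})\le p\Big(\omega+\frac{1+Bk}{\lambda}\sqrt{\frac\Delta m}\Big).\tag{5}$$

Choose $\alpha\le1/2$ so that $\frac{1+Bk}{\lambda}\sqrt{2\alpha\ln(|A|/\epsilon)}\le\epsilon$. If $p\ge\epsilon^s$, the right side of (5) is at most $(\omega+\epsilon)p$. If $0\le p<\epsilon^s$, we use instead that $\mu\le(B/\lambda)\nu$, which gives $w_\nu(S\cup\{i\})\le(B/\lambda)\epsilon^s$. Thus the averages $a_t=\mathbb E_{|S|=t}\,w_\nu(S)$ satisfy $a_0=1$ and
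$$a_{t+1}\le(\omega+\epsilon)a_t+(B/\lambda)\epsilon^s\qquad(t<s).$$
Iterating proves the proposition. ∎

## 8 Proof of Main Theorem

**Theorem 8.1.** *Let $\mathcal G$ be a game with $k\ge2$ players whose question distribution has no Abelian embedding, and let $\omega=\omega^*(\mathcal G)$. For every $0<\delta\le1-\omega$ there are $c,C>0$ such that, for all $n$, every entangled strategy for $\mathcal G^n$ satisfies*
$$\Pr\big[\text{at least }(\omega+\delta)n\text{ coordinates are won}\big]\le Ce^{-cn}.$$
*In particular, if $\omega^*(\mathcal G)<1$ then $\omega^*(\mathcal G^n)\le\exp(-\Omega(n))$.*

*Proof.* Let $\epsilon=\delta/4$. We choose constants in the following order:

- $\beta>0$ with $9^{k\beta}(\omega+\epsilon)\le\omega+2\epsilon$;
- $\eta\in(0,1)$ with $|A|\,\eta^\beta\le\epsilon$;
- $\lambda$ as given by Proposition 6.1 for this $\eta$;
- $\alpha\le\epsilon$ as given by Proposition 7.2 for $\lambda$ and $\epsilon$.

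We may assume that $s=\lfloor\alpha n\rfloor\ge1$. Put $r=\lceil\beta s\rceil$, and let $\nu_t$ and $c_t$ be as in Proposition 6.1.

Fix a strategy with state $\psi$, a set $S$ of size $s$, and the questions and answers in $S$. Let $F_j$ be player $j$'s projector onto these answers, as a function of that player's questions outside $S$. If the questions outside $S$ are drawn from $\nu$, the probability of these answers is
$$\Big\langle\psi,\ \mathbb E_{\nu^{n-s}}\Big[\bigotimes_jF_j\Big]\psi\Big\rangle.$$
Apply Proposition 6.1, sum over the at most $|A|^s$ winning answers, and average over the questions in $S$. We get
$$w_\mu(S)\le\sum_t|c_t|\,w_{\nu_t}(S)+|A|^s\eta^r.$$
The $\nu_t$ and $c_t$ do not depend on $S$. Averaging over $S$ and applying Proposition 7.2,
$$\mathbb E_{|S|=s}\,w_\mu(S)\le9^{k(\beta s+1)}(1+sB/\lambda)(\omega+\epsilon)^s+\epsilon^s\le O(s)\cdot(\omega+2\epsilon)^s.$$

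We conclude by the sampling argument of [IK10]. If at least $(\omega+\delta)n$ coordinates are won, a random set of size $s$ consists of won coordinates with probability at least $(\omega+\delta-s/n)^s\ge(\omega+3\epsilon)^s$. So the probability of winning this many coordinates is at most
$$O(s)\cdot\Big(\frac{\omega+2\epsilon}{\omega+3\epsilon}\Big)^s\le Ce^{-cn}.$$
The last assertion is the case $\delta=1-\omega$. ∎

For decay, it is enough that some hard part of the game has no embedding.

**Corollary 8.2.** *Suppose that a distribution $\mu'$ with $\operatorname{Supp}(\mu')\subseteq\operatorname{Supp}(\mu)$ has no Abelian embedding, and that the game $\mathcal G'$ obtained by replacing $\mu$ with $\mu'$ has entangled value less than $1$. Then $\omega^*(\mathcal G^n)\le\exp(-\Omega(n))$.*

*Proof.* Write $\mu=b\mu'+(1-b)\mu''$ with $0<b<1$. Condition on which coordinates are drawn from $\mu'$, say $m$ of them, and on the questions in all other coordinates. What remains is a strategy for $\mathcal G'^m$. Hence $\omega^*(\mathcal G^n)\le\mathbb E[Ce^{-cm}]=C(1-b+be^{-c})^n$. ∎

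Every two-player game of entangled value less than $1$ has a connected component of value less than $1$, and a connected bipartite support has no Abelian embedding. So Corollary 8.2 contains the exponential decay theorem of [OAI26], although without its explicit rate.

## Appendix A Strict Decrease for Arbitrary Games

**Theorem A.1.** *Let $\mathcal G$ be any $k$-player game with $\omega=\omega^*(\mathcal G)\in(0,1)$. Let $Q=\operatorname{Supp}(\mu)$ and $N=|Q|+1$. There is $c>0$, depending only on $\mu$, such that for all $n\ge N$,*
$$\omega^*(\mathcal G^n)\le\omega-c\cdot\min(\omega,1-\omega)^2.$$

*Proof.* The value is nonincreasing in $n$, so take $n=N$. Consider a strategy with state $\psi$ that wins with probability $\omega-\delta$, where $\delta\ge0$. Implied constants depend only on $\mu$.

For $\mathbf q\in Q^N$, let $P(\mathbf q)$ project onto the answers that win all coordinates. For $I\subseteq[N]$ and $x\in Q$, let $\mathbf q^{I\leftarrow x}$ be $\mathbf q$ with every entry in $I$ replaced by $x$. Define
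$$M_I(\mathbf q)=\mathbb E_{x\sim\mu}\,P(\mathbf q^{I\leftarrow x}),\qquad f_I(\mathbf q)=\langle\psi,M_I(\mathbf q)\psi\rangle.$$
If $I\ne\emptyset$, then $0\le M_I(\mathbf q)\le\omega\cdot\mathrm{Id}$. Indeed, using any shared state, players of $\mathcal G$ can copy their questions into all positions of $I$ and return their answers from one fixed position of $I$.

The mean of $f_{\{N\}}$ under $\mu^N$ is $\omega-\delta$, and $f_{\{N\}}\le\omega$. So $f_{\{N\}}\ge\omega-O(\delta)$ everywhere. For nonempty $I\subseteq[N-1]$, the average of $f_I$ over the last coordinate is an average of values of $f_{\{N\}}$. Since $f_I\le\omega$, it follows that $f_I\ge\omega-O(\delta)$ everywhere. Therefore
$$\|M_I(\mathbf q)\psi-\omega\psi\|^2\le\omega-f_I(\mathbf q)=O(\delta).\tag{6}$$

Choose $\mathbf q$ whose first $N-1$ entries list $Q$. For every $x\in Q$,
$$\sum_{I\subseteq[N-1]}(-1)^{|I|}P(\mathbf q^{I\leftarrow x})=0,$$
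because adding to $I$ the position that already holds $x$ does not change the string. Averaging over $x$ gives
$$P(\mathbf q)=\sum_{\emptyset\ne I\subseteq[N-1]}(-1)^{|I|+1}M_I(\mathbf q).$$
The coefficients sum to $1$, so (6) yields $\|P(\mathbf q)\psi-\omega\psi\|=O(\sqrt\delta)$. Since $P(\mathbf q)$ is a projector, this norm is at least $\min(\omega,1-\omega)$. ∎

## Appendix B Quantum Information

We use natural logarithms, the relative entropy $D(\varrho\|\sigma)=\operatorname{tr}\varrho(\ln\varrho-\ln\sigma)$, and the root fidelity $\mathsf F(\varrho,\sigma)=\|\sqrt\varrho\sqrt\sigma\|_1$. See [Wat18] for background.

**Fact B.1.** *If $\varrho,\sigma$ are states and $\varrho\le t\sigma$, then $D(\varrho\|\sigma)\le\ln t$.*

**Fact B.2.** *Let $Z=(Z_1,\dots,Z_m)$ be classical. For any distribution $\nu$ with full support and any state $\sigma_R$,*
$$\sum_iD(\varrho_{Z_iR}\,\|\,\nu\otimes\varrho_R)\le D(\varrho_{ZR}\,\|\,\nu^m\otimes\varrho_R)\le D(\varrho_{ZR}\,\|\,\nu^m\otimes\sigma_R).$$

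The first inequality is $H(Z|R)\le\sum_iH(Z_i|R)$, a consequence of strong subadditivity. The two sides of the second differ by $D(\varrho_R\|\sigma_R)\ge0$.

**Fact B.3.** *For states $\varrho,\sigma$, we have $\mathsf F(\varrho,\sigma)\ge e^{-D(\varrho\|\sigma)/2}$.*

**Fact B.4 (Uhlmann).** *If vectors $\phi,\phi'\in H\otimes R$ have reduced operators $\varrho,\varrho'$ on $R$, then some unitary $U$ on $H$ satisfies $\langle\phi,(U\otimes I)\phi'\rangle=\mathsf F(\varrho,\varrho')$.*
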